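\documentclass[10pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sx}{\mathsf{x}}
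\newcommand{\sd}{\mathsf{d}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Ginzburg--Landau solutions with multiplicity]{Solutions of the Ginzburg--Landau equations concentrating with multiplicity on codimension-2 minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the self-dual magnetic Ginzburg--Landau equations on a closed manifold of dimension $n\geq3$. Given a codimension-2 minimal submanifold $M$ and an integer $Q\geq1$, we construct solutions concentrating on $M$ with multiplicity $Q$, with pointwise asymptotics. They are modelled on solutions of a nonlinear Jacobi equation for sections of the bundle of $Q$-vortex moduli spaces over $M$. We solve this equation when $M$ is strictly stable under $Q$-valued variations, and for a class of unstable $M$. We also prove that its solvability is necessary for solutions whose vortex set stays within $O(\eps)$ of $M$. The case $Q=1$ is the setting of a theorem of Badran and del Pino. For $Q\geq 2$ their non-degeneracy hypothesis is not sufficient: there is a strictly stable closed geodesic in a 3-manifold which is not a multiplicity-$Q$ limit of degree-$Q$ solutions.
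\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed Riemannian manifold of dimension $n=m+2\geq3$. Let $u$ be a section of a Hermitian line bundle over $N$ and $\nabla=d-iA$ a unitary connection, with curvature $F=dA$. The self-dual magnetic Ginzburg--Landau energy is the integral of
\[
e_\eps=|\nabla u|^2+\eps^2|F|^2+\frac{1}{4\eps^2}(1-|u|^2)^2,
\]
and its critical points solve
\begin{equation}\label{GL}
\begin{cases}
\eps^2\nabla^*\nabla u=\frac12(1-|u|^2)u,\\
\eps^2d^*F=\ip{\nabla u,iu}
\end{cases}\quad\text{on }N.
\end{equation}
Throughout, $M^m\subset N$ is a closed, connected, embedded minimal submanifold whose normal bundle $\nu$ is oriented, and hence is a Hermitian line bundle. Points near $M$ are written $\exp_yz$ with $z\in\nu_y$. The Jacobi operator is $\J=\Delta^\perp+P$, where
\[
\ip{Pz,z}=\sum_{j,k}\ip{\mathrm{II}(e_j,e_k),z}^2+\sum_j\ip{R(z,e_j)e_j,z}
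\]
for an orthonormal basis $e_j$ of $T_yM$. Gluing the pull-back of $\nu$ to the trivial bundle over $N\setminus M$ by means of the section $z/|z|$ gives a line bundle $\mathcal L\to N$. For an integer $Q\geq1$ we look for solutions on $\mathcal L^Q$ such that
\begin{equation}\label{conc}
e_\eps\,d\mathrm{vol}\rightharpoonup2\pi Q\,\mathcal H^m|_M\quad\text{as }\eps\to0.
\end{equation}
For $Q=1$, Badran and del Pino \cite{BdP} constructed such solutions, with a precise description of their profile, when $M$ is non-degenerate and bounds a hypersurface. Our subject is arbitrary $Q$.

The building blocks are the planar vortices of degree $Q$, see \cite{JT}. We identify the space $\M$ of unordered $Q$-tuples $z_1,\dots,z_Q\in\C$ with $\C^Q$ through the power sums $\sigma_k=\sum_\ell z_\ell^k$, and set $p_\sigma(t)=\prod_\ell(t-z_\ell)$. There is a unique smooth function $\psi$ on $\M\times\C$ with
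\begin{equation}\label{psi}
\Delta_t\psi=1-|p_\sigma|^2e^{-\psi},\qquad \psi-\log|p_\sigma|^2\to0\quad\text{as }|t|\to\infty.
\end{equation}
Using the operators $\partial,\bar\partial$ of $\M\times\C$, define
\begin{equation}\label{universal}
\su=p_\sigma e^{-\psi/2},\qquad \sA=\tfrac i2(\bar\partial\psi-\partial\psi),\qquad \sF=d\sA=i\partial\bar\partial\psi.
\end{equation}
The restriction $U_\sigma=(\su_\sigma,\sA_\sigma)$ to $\{\sigma\}\times\C$ solves \eqref{GL} with $\eps=1$. A vector $v\in T_\sigma\M$ gives the zero mode $\sV_v=(\nabla_v\su,\iota_v\sF|_\C)$. We put
\[
G(v,v)=\frac1\pi\int_\C|\sV_v|^2,\qquad V_P(\sigma)=\frac1{2\pi}\int_{\{\sigma\}\times\C}\ip{Pt,t}\,\sF .
\]
The metric $G$ is K\"ahler \cite{Samols}, and we denote its Christoffel symbols on $\C^Q$ by $\Gamma$. Rotations of the plane act on $\M$ by linear isometries. The vortices on the normal planes of $M$ therefore form the vector bundle $\M(\nu)=\nu\oplus\nu^2\oplus\dots\oplus\nu^Q$, with the connection induced by $\nu$. We call a section $\sigma$ of $\M(\nu)$ \emph{balanced} if
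\begin{equation}\label{JQ}
\J_Q(\sigma):=\T(\sigma)+\tfrac12\grad V_P(\sigma)=0,\qquad \T(\sigma):=\Delta^\perp\sigma+\Gamma_\sigma(\nabla_j\sigma,\nabla_j\sigma).
\end{equation}
This is the Euler--Lagrange equation of $\int_M|\nabla\sigma|_G^2-V_P(\sigma)$, and $\J_1=\J$.

On $C^2$ sections, $(\Delta^\perp-1)^{-1}\J_Q$ is a compact perturbation of the identity. We say that a set $\mathcal K$ is \emph{essential} if it has a bounded open neighbourhood $\Omega$ in $C^2$ such that $\mathcal K$ is the set of balanced sections in $\overline\Omega$ and the Leray--Schauder degree of this map on $\Omega$ is not zero. For instance, a balanced section $\sigma$ which is \emph{non-degenerate}, meaning that $\ker\J_Q'(\sigma)=0$, forms an essential set. Our main result is the following.

\begin{theorem}\label{T1}
Let $Q\geq1$, let $\mathcal K$ be an essential set of balanced sections and let $\kappa\in(0,1)$. There is $\tau>0$ such that for all small $\eps>0$ there exist a solution $(u_\eps,A_\eps)$ of \eqref{GL} on $\mathcal L^Q$ and a section $\sigma^\eps$, with $\dist_{C^2}(\sigma^\eps,\mathcal K)\to0$, such that on every normal disc $\{|z|<\tau\}\subset\nu_y$, in the variable $t=z/\eps$,
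\begin{equation}\label{asym}
(u_\eps,A_\eps)=U_{\sigma^\eps(y)}(t)+O\big(\eps^2e^{-\kappa|t|}\big).
\end{equation}
Moreover \eqref{conc} holds and $|u_\eps|\to1$ locally uniformly in $N\setminus M$.

If $\mathcal K=\{\sigma\}$ with $\sigma$ non-degenerate, then $\|\sigma^\eps-\sigma\|_{C^1}=O(\eps)$. If in addition $(y,t)\mapsto p_{\sigma(y)}(t)$ vanishes transversally, the zero set of $u_\eps$ is a smooth submanifold, $O(\eps)$-close in the variables $(y,t)$ to the branched cover $\{p_{\sigma(y)}(t)=0\}$ of $M$.
\end{theorem}

For $Q=1$ and $M$ non-degenerate we may take $\sigma=0$. This gives solutions as in \cite{BdP}, with a smooth zero set $O(\eps^2)$-close to $M$, and with no triviality assumption on $\nu$ or $\mathcal L$. We do not compute the leading term of this displacement.

For $Q\geq2$ the zero section, which corresponds to the radial vortex, is balanced only if $P$ is everywhere a multiple of the identity (see Lemma \ref{moment}). So the existence of balanced sections needs proof. We call $M$ \emph{strictly $Q$-stable} if
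\[
\int_M\sum_{\ell=1}^Q\big(|\nabla^\perp f_\ell|^2-\ip{Pf_\ell,f_\ell}\big)>0
\]
for every nonzero $Q$-valued $W^{1,2}$ section $f=\sum_\ell\delta_{f_\ell}$ of $\nu$, see \cite{DS,Stuvard}. This holds for all $Q$ if $P<0$, for example if $M$ is totally geodesic and $N$ is negatively curved.

\begin{theorem}\label{T2}
An essential set exists, and hence Theorem \ref{T1} applies, in each of the following cases.
\begin{itemize}
\item[(a)] $M$ is strictly $Q$-stable. Then the set of all balanced sections is essential.
\item[(b)] $P=q\,\mathrm{Id}$ for a function $q$, and $\Delta^\perp+kq$ has trivial kernel on $\nu^k$ for $1\leq k\leq Q$. Then $\sigma=0$ is balanced and non-degenerate.
\end{itemize}
\end{theorem}

There is no restriction on the Morse index in (b). Next we show that equation \eqref{JQ} cannot be avoided. No minimality or stability of the solutions is assumed.

\begin{theorem}\label{T3}
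Let $(u_\eps,A_\eps)$ solve \eqref{GL} along a sequence $\eps\to0$. Assume that $|u_\eps|^2>3/4$ outside the $K\eps$-neighbourhood of $M$ for a fixed $K$, and that the flux of $F$ through the normal discs of a small fixed radius tends to $2\pi Q$. Then there is a smooth balanced section $\sigma$ such that, along a subsequence, the rescaled restrictions of $(u_\eps,A_\eps)$ to the normal discs converge to $U_{\sigma(y)}$, in $C^\infty_{\mathrm{loc}}$ modulo gauge and uniformly in $y$.
\end{theorem}

One might expect every non-degenerate $M$ to occur with every multiplicity. This is false, even if $M$ is strictly stable in the usual sense.

\begin{theorem}\label{T4}
\begin{itemize}
\item[(a)] For every $n\geq3$ there is a strictly stable $M^{n-2}\subset N^n$ with no balanced section for $Q=2$. Hence it carries no solutions as in Theorem \ref{T3} with $Q=2$.
\item[(b)] For every $Q\geq2$ there is a strictly stable closed geodesic $M$ in a closed oriented $3$-manifold such that no sequence of solutions of \eqref{GL} on $\mathcal L^Q$ satisfies \eqref{conc}.
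\end{itemize}
\end{theorem}

Two questions are left open. We do not decide which balanced sections outside essential sets are realized. For $n\geq4$, part (a) does not exclude solutions whose vortex set approaches $M$ more slowly than $O(\eps)$.

\medskip
Pigati and Stern \cite{PS} proved that solutions of bounded energy concentrate on stationary integral varifolds. The converse for non-degenerate $M$ and $Q=1$ was treated by gluing in \cite{Brendle,BdP}, and variationally by De Philippis and Pigati \cite{DP}. The papers \cite{Brendle,DP} already allow nontrivial bundles. The $\Gamma$-convergence theorem of \cite{PPS} covers minimizers of any multiplicity, but does not describe their profile.

The closest work with $Q\geq2$ is the recent paper of Li and Orriols \cite{LO}. They start from a family of \emph{global minimizers} which is assumed to satisfy \eqref{conc}. They extract either a $Q$-valued Jacobi field or, in a $W^{1,2}$ sense, a minimizer of the functional associated with \eqref{JQ}. That functional, the ansatz of Section \ref{S2} (used there as a competitor) and the strict convexity of the second moment on $\M$ are all found in \cite{LO}. Here we construct solutions near a prescribed $M$, which need not minimize area, we derive \eqref{JQ} for general critical points, and we show that it is a true obstruction.

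Sections of vortex moduli bundles were used by Taubes \cite{TaubesGr} to glue Seiberg--Witten solutions along multiply covered curves. Theorem \ref{T4} was suggested by the absence of such solutions along multiply covered hyperbolic Reeb orbits \cite{TaubesECH}. The reduction to $\M$ goes back to Manton \cite{Manton}, and was justified for evolution problems by Stuart \cite{Stuart} and by Geevechi and Jerrard \cite{GJ}.

\subsection{Notation and planar facts}
From now on $N$ carries the metric $\eps^{-2}g$, in which \eqref{GL} becomes the system with $\eps=1$. Sections of $\M(\nu)$ are still measured with $g$, and we write $M_\eps$ when the rescaled metric is meant. For $U=(u,A)$ set $w=\frac12(1-|u|^2)$, $e=|\nabla u|^2+|F|^2+w^2$ and
\[
S(U)=\big(\nabla^*\nabla u-wu,\ d^*F-\ip{\nabla u,iu}\big),\qquad \Theta_U\chi=(i\chi u,d\chi).
\]
By gauge invariance, $S(U)$ is $L^2$-orthogonal to the range of $\Theta_U$. The gauge-fixed linearization $L_U=S'(U)+\Theta_U\Theta_U^*$ is
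\[
L_U(\phi,a)=\big(\nabla^*\nabla\phi+(|u|^2-w)\phi+2ia\cdot\nabla u,\ (d^*d+dd^*)a+|u|^2a+2\ip{\phi,i\nabla u}\big).
\]
On an oriented surface, Bogomolny's identity gives $S(U)=\D_U^*\B(U)$, where $\B(U)=(\nabla_1u+i\nabla_2u,\,F_{12}-w)$ and $\D_U=\B'(U)$.

We use the following known facts about planar vortices \cite{JT,Stuart,TaubesGr}, see also \cite[\S2]{GJ} and \cite[\S2]{LO}.
\begin{itemize}
\item[(V1)] $\B(U_\sigma)=0$, and every planar solution of finite energy and flux $2\pi Q$ is gauge equivalent to some $U_\sigma$.
\item[(V2)] The function $h=\log|\su|^2$ is negative. It is $O(e^{-\kappa|t|})$ at infinity for every $\kappa<1$, together with its derivatives in $(\sigma,t)$, locally uniformly in $\sigma$.
\item[(V3)] The operator $L_{U_\sigma}=\D^*\D+\Theta\Theta^*$ has kernel $\{\sV_v\}$ and is coercive on its orthogonal complement. In particular, decaying solutions of $\D\Phi=0$ have the form $\sV_v+\Theta\chi$.
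\end{itemize}
Define $\Pi_0\Phi\in T_\sigma\M$ by requiring $\sV_{\Pi_0\Phi}$ to be the $L^2$ projection of $\Phi$ onto this kernel. Since $\sF_{12}=w$ and $\Delta h=4\pi\sum\delta_{z_\ell}-2w$, we have
\begin{equation}\label{moments}
\sum_\ell z_\ell^k=\frac1{2\pi}\int_\C t^k\,\sF .
\end{equation}
For constant vector fields $v$ on $\C^Q$ we also have
\begin{equation}\label{proj}
\Pi_0\nabla_v\sV_v=\Gamma(v,v),\qquad \Pi_0(\nabla_{Pt}\su,\iota_{Pt}\sF)=-\tfrac12\grad V_P.
\end{equation}
Indeed, $\Pi_0\nabla_v\sV_{v'}$ defines a metric connection on $\M$. It is torsion-free because $\nabla_v\sV_{v'}-\nabla_{v'}\sV_v=-\Theta\,\sF(v,v')$. For the second formula write $\sV_v=(\phi,a)$. The planar equations give $e=w-\Delta w$ and $\partial_ve=2\partial_\alpha(\ip{\nabla_\alpha\su,\phi}+\sF_{\alpha\beta}a_\beta)$, and we integrate against $\ip{Pt,t}$.

Let $\mu=V_{\mathrm{Id}}$, and let $\sE(\sigma)=(k\sigma_k)_k$ be the vector field which dilates the zeros. The next lemma is proved in Section \ref{S8}. Most of it is in \cite[\S2.3]{LO}, but we need the sharp lower bounds in (iii).

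\begin{lemma}\label{moment}
With constants depending only on $Q$, the following hold.
\begin{itemize}
\item[(i)] $\int|h|\leq C$, $w\leq C\sum_\ell e^{-c|t-z_\ell|}$ and $\mu=\sum|z_\ell|^2+O(1)$. If $\ip{Pt,t}=q|t|^2+\RE(q't^2)$, then $V_P=q\mu+\RE(q'\sum z_\ell^2)$.
\item[(ii)] $\grad\mu=2\sE$ and $\mu-C\leq|\sE|_G^2\leq\mu$.
\item[(iii)] $2G\leq\Hess\mu\leq CG$. If $\sV_v=(\phi,a)$, then $\frac1\pi\int|a|^2/w\leq\Hess\mu(v,v)$.
\end{itemize}
\end{lemma}

Finally, we record a standard fact about the scalar operator $-\Delta+|u|^2$ in bounded geometry.
\begin{itemize}
\item[(MP)] Suppose that $|u|\leq1$ and that $\int|u|^2\geq c>0$ on every ball of some fixed radius. By Poincar\'e's inequality $-\Delta+|u|^2$ is uniformly coercive, also with small exponential weights. Its inverse is therefore uniformly bounded on $L^\infty$ and on $L^1$, and the comparison principle holds for bounded functions.
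\end{itemize}

\section{The first approximation}\label{S2}

Fix $\tau>0$ such that the tube $\{|z|<5\tau\}$ is embedded. Let $\zeta(|z|)$ be a cut-off function equal to $1$ for $|z|\leq\tau$ and to $0$ for $|z|\geq2\tau$. Fix $\gamma\in(0,1)$ and $R>0$, and consider sections with
\begin{equation}\label{ball}
\|\sigma\|_{C^{2,\gamma}(M)}\leq R.
\end{equation}
In Sections \ref{S2}--\ref{S4} constants may depend on $R$, but not on $\sigma$ or $\eps$.

In a local unit frame of $\nu$ write $\nabla^\perp=d-i\varpi$ and $t=z/\eps\in\C$. Define $W=W_\sigma=(u,A)$ by
\begin{equation}\label{W}
u=\su(\sigma(y),t),\qquad A=\sA_{(\sigma(y),t)}\big(\nabla\sigma,\ dt-i\varpi t\big)+Q\varpi .
\end{equation}
Under simultaneous rotation of $\sigma$ and $t$ by an angle $\theta$, the form $\sA$ is invariant and $\su$ is multiplied by $e^{iQ\theta}$. Thus \eqref{W} defines a pair on $\mathcal L^Q$ over the tube. By (V2), $A$ differs from the pull-back of $\sA$ under $(y,t)\mapsto(\sigma(y),t)$ by $\varpi$ times an exponentially decaying function.

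To extend $W$ to $N$, replace $\psi$ by $\zeta\psi+(1-\zeta)\log|p_\sigma|^2$ in \eqref{universal}. For $|z|\geq2\tau$ the section $u=p_\sigma/|p_\sigma|=(t/|t|)^Qe^{i\chi}$ is then parallel, and $\chi$ is small. We cut $\chi$ off between $3\tau$ and $4\tau$, and keep the connection for which $u$ is parallel. Then $S(W)=0$ outside $\{|z|<2\tau\}$. By (V2), all errors caused by $\zeta$ are exponentially small in $1/\eps$ in the norms below, and we omit them.

\subsection{The operator in coordinates}
The indices $\alpha,\beta\in\{1,2\}$ are normal, $j,k\in\{3,\dots,n\}$ are tangential, and $a,b$ are arbitrary. \emph{Adapted coordinates} $(x,t)$ at $y_0\in M$ are defined as follows: $\eps x$ are normal coordinates of $M$ at $y_0$, and $t$ refers to a unit frame of $\nu$ which is parallel along the rays from $y_0$. In particular $\varpi=0$ and $d^*\varpi=0$ at $y_0$. By the usual expansion in Fermi coordinates and the minimality of $M$, the rescaled metric satisfies, at $x=0$,
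\begin{equation}\label{metric}
\begin{gathered}
g_{jk}=\delta_{jk}+O(\eps),\quad g_{j\alpha}=O(\eps^2),\quad g_{\alpha\beta}=\delta_{\alpha\beta}+O(\eps^2),\quad \partial_jg_{ab}=O(\eps^2),\\
\textstyle\sum_j\partial_jg_{j\alpha}=O(\eps^3),\qquad \log\sqrt{\det(g_{jk})}=-\tfrac12\eps^2\ip{Pt,t}+O(\eps^3).
\end{gathered}
\end{equation}
The errors grow at most polynomially in $t$ and may be differentiated in $t$. For a pair $U$, let $Z_j=(\nabla_ju,F_{j\alpha}dt^\alpha)$. For $\Phi=(\phi,a)$, let $\Phi^{\mathrm v}$ be its restriction to a normal disc.

\begin{lemma}\label{coord}
Let $\eps\leq\lambda\leq1$. Suppose that on the disc $x=0$ the quantities $w,\nabla u,F$ are $O(e^{-c|t|})$ and the quantities $\nabla_ju,F_{ja}$ are $O(\lambda e^{-c|t|})$, together with their first derivatives. Then on this disc, for every $c'<c$,
\begin{equation}\label{Sv}
S(U)^{\mathrm v}=\D^*\B-g^{jk}\nabla_jZ_k+\eps^2(\nabla_{Pt}u,\iota_{Pt}F)^{\mathrm v}+O(\eps^2\lambda e^{-c'|t|}).
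\end{equation}
Here $\B$ and $\D$ refer to the restriction of $U$ and to the induced metric of the disc.
\end{lemma}

\begin{proof}
Insert \eqref{metric} into
\[
\nabla^*\nabla u=-\frac{1}{\sqrt{\det g}}\nabla_a\big(\sqrt{\det g}\,g^{ab}\nabla_bu\big),\qquad (d^*F)^b=-\frac1{\sqrt{\det g}}\partial_a\big(\sqrt{\det g}\,F^{ab}\big).
\]
The terms with only normal indices give the operator $S=\D^*\B$ of the disc. They also give the third term in \eqref{Sv}, which comes from $\partial_\alpha\log\sqrt{\det(g_{jk})}$. The terms with $a=j$ give $-g^{jk}\nabla_jZ_k$ at leading order. In what remains we use
\begin{equation}\label{commute}
\nabla_j\nabla_au=\nabla_a\nabla_ju-iF_{ja}u,\qquad \partial_jF_{ab}=\partial_aF_{jb}-\partial_bF_{ja}.
\end{equation}
Each remaining term then contains either a coefficient $O(\eps^3)$, such as $\sum_j\partial_jg^{j\alpha}$, or a coefficient $O(\eps^2)$ multiplying $\nabla_ju$, $F_{ja}$ or one of their derivatives.
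\end{proof}

\subsection{The error}
Let $\varrho=\eps^{-1}\chi_0(\sqrt{\eps^2+|z|^2})$, where $\chi_0$ is smooth, $\chi_0(s)=s$ for $s\leq3\tau$, $\chi_0$ is constant for $s\geq4\tau$, and $0\leq\chi_0'\leq1$. We extend $\varrho$ to $N$ as a constant. Then $|\nabla\varrho|\leq1$ and $|\Delta\varrho|\leq C/\varrho$. Set
\[
\|\Phi\|_k=\|e^{\kappa\varrho}\Phi\|_{C^{k,\gamma}(N)}.
\]
The H\"older norms are taken on unit balls, in the trivializations given by adapted coordinates near $M$ and by $(z/|z|)^Q$ away from $M$.

For a section $b$ of $\M(\nu)$ let $\sK b=\zeta\sV_{b(y)}$, with the zero mode taken at $\sigma(y)$. Its 1-form part is extended by zero on the horizontal spaces of the normal connection. Define the section $\Pi\Phi$ by
\[
\int_{\nu_y}\zeta\,\ip{\Phi^{\mathrm v}-\zeta\sV_{\Pi\Phi(y)},\sV_v}\,dt=0\quad\text{for all }v.
\]
Then $\Pi\sK=\mathrm{Id}$. For $k\leq2$, both operators are uniformly bounded with respect to $\|\cdot\|_k$ and $C^{k,\gamma}(M_\eps)$.

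\begin{lemma}\label{error}
We have $\|S(W)\|_0\leq C\eps^2$ and $\|\Pi S(W)+\eps^2\J_Q(\sigma)\|_{C^{0,\gamma}(M_\eps)}\leq C\eps^3$.
\end{lemma}

\begin{proof}
We compute at $x=0$ in adapted coordinates. All terms decay like $e^{-\kappa'|t|}$ for some $\kappa'>\kappa$. Let $v_j=\nabla_j\sigma(y_0)$. Since $\varpi$ and $d^*\varpi$ vanish at $y_0$,
\[
Z_j=\eps\sV_{v_j},\qquad \nabla_jZ_j=\eps^2\big(\sV_{\Delta^\perp\sigma}+\nabla_{v_j}\sV_{v_j}\big).
\]
Moreover $\nabla_jZ_k$, $F_{jk}$ and $\nabla F_{jk}$ are $O(\eps^2)$. The $dx^j$-component of $S(W)$ is therefore $-\Theta^*Z_j+O(\eps^2)=O(\eps^2)$.

For the other components we apply Lemma \ref{coord} with $\lambda=\eps$. The restriction of $W$ is a Euclidean vortex, and the metric of the disc is Euclidean up to $O(\eps^2)$. Hence $\B=O(\eps^2)$, and up to $O(\eps^4)$ the term $\D^*\B$ lies in the range of the Euclidean operator $\D^*$, which is annihilated by $\Pi_0$. So $S(W)=O(\eps^2)$, and \eqref{proj} gives $\Pi S(W)=-\eps^2\J_Q(\sigma)+O(\eps^3)$.

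The curvature of $W$ involves only first derivatives of $\sigma$. Thus every term above is a smooth function of $y_0$, $t$ and the $2$-jet of $\sigma$ at $y_0$, and the estimates persist after differentiation in these variables. The H\"older bounds now follow from \eqref{ball}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

We look for a solution $U=W+\Phi$. We first solve the corrected problem
\begin{equation}\label{corrected}
S(W+\Phi)+\Theta_{W+\Phi}\Theta_W^*\Phi=\sK b .
\end{equation}
As in \cite{Brendle,BdP}, the gauge term is harmless. If $b=0$, the two terms on the left are $L^2$-orthogonal, so both vanish. The left-hand side of \eqref{corrected} equals $S(W)+L_W\Phi+\mathcal N(\Phi)$, where $\mathcal N$ consists of quadratic and cubic terms in $\Phi,\nabla\Phi$. On the unit ball,
\[
\|\mathcal N(\Phi)-\mathcal N(\Phi')\|_0\leq C(\|\Phi\|_2+\|\Phi'\|_2)\|\Phi-\Phi'\|_2.
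\]
The linear theory is contained in the following result, which is proved in Section \ref{S4}.

\begin{proposition}\label{linear}
For small $\eps$ the operator $L_W+\sK\Pi:C^{2,\gamma}\to C^{0,\gamma}$ is invertible. With $\sR=\Pi L_W+\eps^2\Delta^\perp\Pi$, we have
\[
\|\Phi\|_2\leq C\|(L_W+\sK\Pi)\Phi\|_0,\qquad \|\sR\Phi\|_{C^{0,\gamma}(M_\eps)}\leq C\eps\|\Phi\|_2.
\]
\end{proposition}

By Proposition \ref{linear}, Lemma \ref{error} and the contraction principle, the equation
\begin{equation}\label{fixed}
(L_W+\sK\Pi)\Phi=\sK\sR\Phi-(1-\sK\Pi)\big(S(W)+\mathcal N(\Phi)\big)
\end{equation}
has a unique solution in a ball of small radius independent of $\eps$, and $\|\Phi\|_2\leq C\eps^2$. Applying $\Pi$ to \eqref{fixed} gives $(1-\eps^2\Delta^\perp)\Pi\Phi=0$, so $\Pi\Phi=0$. Hence \eqref{corrected} holds with
\[
b=\Pi S(W)+\Pi\mathcal N(\Phi)+\sR\Phi=:-\eps^2\big(\J_Q(\sigma)-\mathcal G_\eps(\sigma)\big).
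\]
We have $\|\mathcal G_\eps(\sigma)\|_{C^{0,\gamma}(M_\eps)}\leq C\eps$, and so
\begin{equation}\label{Gsmall}
\|\mathcal G_\eps(\sigma)\|_{C^0(M)}\leq C\eps,\qquad \|\mathcal G_\eps(\sigma)\|_{C^{0,\gamma}(M)}\leq C\eps^{1-\gamma}.
\end{equation}

It remains to solve $\J_Q(\sigma)=\mathcal G_\eps(\sigma)$. Let $\Omega$ be as in the definition of an essential set. By Schauder's estimates we can fix $R$ so that every $\sigma\in\overline\Omega$ with $\|\J_Q(\sigma)\|_{C^{0,\gamma}}\leq1$ satisfies \eqref{ball}. The set $\mathcal C$ defined by \eqref{ball} is compact and convex in $C^2$, so there is a continuous retraction $r:C^2\to\mathcal C$.

For fixed $\eps$ the map $\mathcal G_\eps:(\mathcal C,C^2)\to C^0$ is continuous. Indeed, if a sequence of sections converges in $\mathcal C$, the corresponding $\Phi$ subconverge in $C^2$ to a small solution of the limiting equation \eqref{fixed}, and that solution is unique. By \eqref{Gsmall} and interpolation, $(\Delta^\perp-1)^{-1}\mathcal G_\eps\circ r$ is then a continuous compact map of $C^2$ into itself, which tends to zero uniformly as $\eps\to0$. The degree is stable under such perturbations. So for small $\eps$ there is $\sigma^\eps\in\Omega$ with
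\[
\J_Q(\sigma^\eps)=\mathcal G_\eps(r(\sigma^\eps)).
\]
Our choice of $R$ gives $r(\sigma^\eps)=\sigma^\eps$, and hence $b=0$. Thus $W+\Phi$ solves \eqref{GL}, and it is smooth after a change of gauge.

By compactness of $\mathcal C$ we have $\dist_{C^2}(\sigma^\eps,\mathcal K)\to0$. The bound $\|\Phi\|_2\leq C\eps^2$ yields \eqref{asym}, \eqref{conc} and the convergence of $|u_\eps|$. If $\mathcal K=\{\sigma\}$ is non-degenerate, then, since $\J_Q$ is semilinear,
\[
\|\sigma^\eps-\sigma\|_{C^1}\leq C\|\J_Q'(\sigma)(\sigma^\eps-\sigma)\|_{C^0}\leq C\eps+C\|\sigma^\eps-\sigma\|_{C^1}^2,
\]
and so $\|\sigma^\eps-\sigma\|_{C^1}\leq C\eps$. In this case $u_\eps$ has no zeros outside a region $|t|\leq C$. In that region $u_\eps-\su(\sigma(y),t)=O(\eps)$ in $C^1$ with respect to $(y,t)$. The statement on the zero set follows from the implicit function theorem. \qed

\section{Proof of Proposition \ref{linear}}\label{S4}

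Let $L_0$ be the operator $L_U$ on $\R^m\times\C$ for the $x$-independent pair $U=U_{\sigma_0}$, where $\sigma_0\in\M$. It acts as $-\Delta_x+L_{U_{\sigma_0}}$ on $\Phi^{\mathrm v}$ and as $-\Delta+|u|^2$ on the $dx^j$-components. In particular $\Pi_0L_0=-\Delta_x\Pi_0$.

\begin{lemma}\label{linLiouville}
Let $|\Phi|\leq Ce^{-c|t|}$ on $\R^m\times\C$. If $L_0\Phi=0$, then $\Phi=\sV_v$ with $v$ constant. If $L_0\Phi+\sV_{\Pi_0\Phi}=0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
The bounded function $v=\Pi_0\Phi$ satisfies $\Delta v=0$ in the first case and $\Delta v=v$ in the second. It is therefore constant, respectively zero. In both cases $\Phi'=\Phi-\sV_v$ satisfies $L_0\Phi'=0$ and $\Pi_0\Phi'=0$. By (V3) and (MP), the bounded function $f(x)=\int|\Phi'|^2dt$ satisfies $\Delta f\geq cf$. Hence $f=0$.
\end{proof}

Take adapted coordinates at $y_0$, restricted to $|x|\leq1$, and let $\sigma_0=\sigma(y_0)$. The coefficients of $L_W-L_0$ are $O(\eps)$ in $C^{0,\gamma}$, up to a polynomial factor in $t$. The same holds for $\eps^2\Delta^\perp-\Delta_x$. The integral kernel of $\Pi-\Pi_0\zeta$ is $O(\eps e^{-c|t|})$ in $C^{2,\gamma}$. The estimate for $\sR$ thus follows from $\Pi_0L_0+\Delta_x\Pi_0=0$.

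The operator $L_W+\sK\Pi$ is a compact perturbation of a Laplacian, so it has index zero. By Schauder's estimates and interpolation, it suffices to prove
\[
\sup e^{\kappa\varrho}|\Phi|\leq C\|(L_W+\sK\Pi)\Phi\|_0 .
\]
Suppose instead that, along a sequence $\eps\to0$ and for some sections satisfying \eqref{ball}, the supremum is $1$ and the norm on the right tends to zero. We have $|\sK\Pi\Phi|\leq Ce^{-\kappa'\varrho}$ with $\kappa'>\kappa$. Given $\theta>0$, Kato's inequality provides $R_1$ such that, for small $\eps$,
\[
(-\Delta+1-\theta)|\Phi|\leq\theta e^{-\kappa\varrho},\qquad(-\Delta+1-\theta)e^{-\kappa\varrho}\geq(1-\kappa^2-2\theta)e^{-\kappa\varrho}\quad\text{on }\{\varrho>R_1\}.
\]
We take $4\theta<1-\kappa^2$. By the maximum principle, the supremum is attained in $\{\varrho\leq R_1\}$. In adapted coordinates at the projection of the maximum point, a subsequence converges to a nonzero solution of $L_0\Phi+\sV_{\Pi_0\Phi}=0$ with $|\Phi|\leq e^{-\kappa|t|}$. This contradicts Lemma \ref{linLiouville}. \qed

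\section{Proof of Theorem \ref{T2}}\label{S5}

If $P=q\,\mathrm{Id}$, Lemma \ref{moment} gives $\J_Q(\sigma)=\T(\sigma)+q\sE(\sigma)$. So $\sigma=0$ is balanced, and $\J_Q'(0)$ acts on $\nu^k$ as $\Delta^\perp+kq$. This proves (b). For (a) we need a priori bounds.

\begin{lemma}\label{gradient}
A sequence of $C^2$ sections which is bounded in $C^0$ and satisfies $\|\T(\sigma)\|_\infty\leq C+o(1)\|\nabla\sigma\|_\infty^2$ is bounded in $C^{1,\gamma}$ for every $\gamma<1$.
\end{lemma}

\begin{proof}
By $W^{2,p}$ estimates it suffices to bound $\|\nabla\sigma\|_\infty$. If this norm is unbounded, we rescale at a maximum point so that it becomes $1$. In the limit we obtain a nonconstant smooth harmonic map $\sigma:\R^m\to\M$ with relatively compact image. The monotonicity formula gives $\int_{B_r}|\nabla\sigma|^2\geq cr^{m-2}$ for $r\geq1$; this is trivial for $m\leq2$. By Lemma \ref{moment}, $\Delta\mu(\sigma)\geq2|\nabla\sigma|_G^2$. So the mean of $\mu(\sigma)$ on $\partial B_r$ has derivative at least $c/r$. This is impossible, since $\mu(\sigma)$ is bounded.
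\end{proof}

Replace $P$ by $P_s=(1-s)P-s\,\mathrm{Id}$, $0\leq s\leq1$. Each $P_s$ satisfies the strict $Q$-stability inequality. We claim that the corresponding balanced sections are uniformly bounded. By Lemma \ref{moment}, $\sE V_{P_s}=2V_{P_s}+O(1)$, and a balanced section satisfies
\begin{equation}\label{virial}
\Delta\mu(\sigma)=\Hess\mu(\nabla_j\sigma,\nabla_j\sigma)-(\sE V_{P_s})(\sigma).
\end{equation}
Since $|V_{P_s}|\leq C\mu$ and $\min\mu>0$, we get $\Delta\mu(\sigma)\geq-C\mu(\sigma)$. Hence $\sup\mu(\sigma)\leq CH^2$, where $H^2=\int_M\mu(\sigma)$.

Suppose that $H\to\infty$ along a sequence with $s\to s_0$. Let $\mm(y)$ be the image of the measure $\frac1{2\pi}w\,dt$ of the vortex $\sigma(y)$ under $t\mapsto t/H$. It has mass $Q$. Let $W_2$ be the quadratic Wasserstein distance. Since $\frac1{2\pi}w-\sum\delta_{z_\ell}=-\frac1{4\pi}\Delta h$, Lemma \ref{moment}(i) shows that
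\[
W_2\Big(\mm(y),\sum_\ell\delta_{z_\ell(y)/H}\Big)\to0\quad\text{uniformly in }y.
\]
In particular, in local unit frames all these measures lie in a compact set for $W_2$.

Let $X$ be a local unit vector field on $M$, and use a frame of $\nu$ which is parallel along $X$. If $\sV_v=(\phi,a)$, then $\partial_vw=\partial_1a_2-\partial_2a_1$. This is a continuity equation with speed $|a|/w$. By Lemma \ref{moment}(iii), for every fixed measure $\mm_0$,
\begin{equation}\label{speed}
|X\,W_2(\mm,\mm_0)|^2\leq\frac1{2H^2}\Hess\mu(\nabla_X\sigma,\nabla_X\sigma).
\end{equation}
Integrating \eqref{virial}, we find
\begin{equation}\label{virial2}
\frac1{2H^2}\int_M\Hess\mu(\nabla_j\sigma,\nabla_j\sigma)=\int_M\int\ip{P_st,t}\,d\mm(y)+o(1).
\end{equation}
A change of frame adds only a bounded term to the derivative in \eqref{speed}. So the functions $W_2(\mm,\mm_0)$ are locally bounded in $W^{1,2}$. We apply Rellich's theorem for a countable dense set of $\mm_0$. A subsequence of $\mm$ then converges almost everywhere to a $Q$-valued section $f$, and $\int|f|^2=1$ by dominated convergence.

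On $Q$-points, $W_2$ is Almgren's distance. The metric definition of Sobolev maps in \cite{DS} gives $|\nabla^\perp_Xf|=\sup|X\,W_2(f,\mm_0)|$, the supremum being over a countable dense set of $Q$-points. Hence $f\in W^{1,2}$, and $|\nabla^\perp_Xf|$ is bounded by the weak $L^2$ limit of the square root of the right-hand side of \eqref{speed}. Summing over an orthonormal frame and using \eqref{virial2}, we obtain
\[
\int_M|\nabla^\perp f|^2\leq\int_M\sum_\ell\ip{P_{s_0}f_\ell,f_\ell}.
\]
This contradicts strict $Q$-stability, and the claim follows.

By Lemma \ref{gradient} and Schauder's estimates, the balanced sections for all $s$ lie in a fixed open ball $\Omega$ of $C^2$. For $s=1$, \eqref{virial} gives $\Delta\mu(\sigma)\geq2|\sE(\sigma)|_G^2$, so $\sigma=0$. This solution is non-degenerate by (b). By homotopy invariance the degree on $\Omega$ is nonzero for $s=0$ as well. \qed

\section{Proof of Theorem \ref{T3}}\label{S6}

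\subsection{Identities and decay}
Let $U$ be a solution, so that $|u|\leq1$ by the maximum principle. Let $\Z=\{|u|^2\leq3/4\}$ and $\sd=\dist(\cdot,\Z)$. Differentiating the equations as in \cite{PS} gives
\begin{equation}\label{bochner}
\begin{aligned}
(\nabla^*\nabla+|u|^2-w)\nabla_au&=2iF_{ba}\nabla_bu+\mathrm{Rm}*\nabla u,\\
(\nabla^*\nabla+|u|^2)F_{ab}&=2\ip{i\nabla_au,\nabla_bu}+\mathrm{Rm}*F,\\
(-\Delta+|u|^2)w&=|\nabla u|^2,
\end{aligned}
\end{equation}
where $\mathrm{Rm}=O(\eps^2)$. The 2-form $2\ip{i\nabla_au,\nabla_bu}$ has norm at most $|\nabla u|^2$, so
\begin{equation}\label{discrepancy}
(-\Delta+|u|^2)(|F|-w)\leq C|\mathrm{Rm}||F|.
\end{equation}
Assume that (MP) applies, as it does under the hypotheses of Theorem \ref{T3}. Then $\sup(|F|-w)\leq C\eps^2\sup|F|$, and so $|F|\leq w+C\eps^2$. Hence $U$ is bounded in every $C^k$ in local Coulomb gauges. Outside $\Z$ we have $w<1/8$, and therefore
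\[
\Delta|\nabla u|\geq(1-5w-C\eps^2)|\nabla u|\geq\tfrac13|\nabla u|.
\]
We apply exponential barriers first to $|\nabla u|$, then to $w$ and $|F|$. With interior estimates, this gives
\begin{equation}\label{decay}
|\nabla^k(w,\nabla u,F)|\leq C_ke^{-c\sd}.
\end{equation}

Consider now flat $\R^m\times\C$. Let $F'=(F_{jk})$ be the tangential part of $F$, and set
\[
\xi=w-F_{12},\quad\eta=\nabla_1u+i\nabla_2u,\quad \sk=\sum_j|\nabla_ju|^2+\sum_{j,\alpha}F_{j\alpha}^2+|F'|^2,\quad\sx=\sk+\xi^2+|\eta|^2.
\]
Then $e=\sx+\sJ_{12}$, where $\sJ=F+d\ip{\nabla u,iu}$ is the closed form with components $2wF_{ab}+2\ip{i\nabla_au,\nabla_bu}$. The function $\sx$ is the excess density of \cite{DHP}. From \eqref{bochner} we get
\begin{equation}\label{xieta}
(-\Delta+|u|^2)\xi=\sum_j|\nabla_ju|^2+|\eta|^2,\qquad(\nabla^*\nabla+1-w-2\xi)\eta=2i(F_{j1}+iF_{j2})\nabla_ju.
\end{equation}
The stress tensor $T_{ab}=e\delta_{ab}-2\ip{\nabla_au,\nabla_bu}-2F_{ac}F_{bc}$ is divergence-free \cite{PS}. Direct computation gives
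\begin{equation}\label{stress}
\begin{gathered}
\sum_j(e-T_{jj})=2\sk+2|F'|^2,\qquad T_{11}+T_{22}=2\sk+2|F'|^2+2(w^2-|F|^2),\\
|T_{\alpha\beta}|\leq C\sk+C\sqrt e\,(|\xi|+|\eta|).
\end{gathered}
\end{equation}
We need an auxiliary Liouville lemma, which is proved in Section \ref{S8}.

\begin{lemma}\label{Liouville}
Let $U$ be a solution on $\R^m\times\C$ with $|u|\leq1$ and flux $2\pi Q$ on the fibres. Suppose that $w,\nabla u,F$ and their derivatives are $O(e^{-c|t|})$. Then $U$ is gauge equivalent to an $x$-independent vortex $U_{\sigma_0}$.
\end{lemma}

\subsection{Estimates near $M$}
We return to the sequence in Theorem \ref{T3}. In the tube we use orthonormal frames $e_\alpha,e_j$ obtained from frames of $\nu$ and $TM$ by parallel transport along normal geodesics. In these frames we define $\xi$, $\eta$ and $Y_j=(\nabla_{e_j}u,\iota_{e_j}F)$. Put
\[
\lambda=\eps+\sup|Y|.
\]
By \eqref{decay} and Lemma \ref{Liouville}, every blow-up limit along $M$ is a planar vortex. Thus $\lambda\to0$ and $\sup(|\xi|+|\eta|)\to0$. Below, the symbol $O(\cdot)$ includes a factor $e^{-c|t|}$ and applies to derivatives as well. The constant $c>0$ may decrease from line to line, so that boundary values on $|z|=\tau$ are negligible.

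The Levi-Civita connection differs from the connection pulled back from $\nu\oplus TM$ by $\eps\,\mathsf a(y,z)$, where $\mathsf a$ is a smooth matrix-valued 1-form independent of $\eps$. On $M$ it is given by the second fundamental form, so $\mathsf a_\alpha(y,0)=0$. Let $\sX=(\nabla u,F)$. With respect to the pulled-back connection, $Y,\xi,\eta$ satisfy the flat equations \eqref{bochner}, \eqref{xieta} up to errors of the form
\begin{equation}\label{err}
\eps\,\mathsf a_b(y,z)*\nabla_b\sX+\eps^2\,\mathsf a'(y,z)*\sX,
\end{equation}
with $\mathsf a'$ smooth. In particular $Y$ solves a linear elliptic system with bounded coefficients and source $O(\eps)$, whose operator approaches $\nabla^*\nabla+1$ for large $|t|$. Barriers and interior estimates give $Y=O(\lambda)$. By \eqref{commute}, $\nabla_j\sX=O(\lambda)$, so \eqref{err} is $O(\eps\lambda)$. For small $\eps$ we have $1-w-2\xi\geq1/4$. The maximum principle applied to \eqref{xieta}, first for $\eta$ and then for $\xi$, now yields
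\begin{equation}\label{quadratic}
\xi,\eta=O(\lambda^2).
\end{equation}

\subsection{The equation for the moments}
In view of \eqref{moments}, define a bounded sequence of sections by
\[
\sigma^\eps_k(y)=\frac1{2\pi}\int_{\nu_y}\zeta\,t^kF,\qquad1\leq k\leq Q.
\]
We claim that
\begin{equation}\label{claim}
\lambda\leq C\eps\big(1+\|\nabla\sigma^\eps\|_\infty\big),\qquad\eps^2\|\J_Q(\sigma^\eps)\|_\infty=o(\lambda^2).
\end{equation}
Take any points $y_\eps\in M$ and adapted coordinates there, with frames of $TM$ and $\nu$ parallel along the rays from $y_\eps$. Pass to a subsequence along which $y_\eps$ converges, $\eps/\lambda\to\theta$, and $U$ converges modulo gauge to a vortex $U_{\sigma_0}$. Then $\sigma_0=\lim\sigma^\eps(y_\eps)$.

By \eqref{bochner}, the limit of $Y_j/\lambda$ lies in the kernel of $L_0$. By Lemma \ref{linLiouville} it equals $\sV_{v_j}$ with $v_j$ constant. The fields $Z_j/\lambda$ have the same limit, so $\nabla_jZ_k=o(\lambda)$. Since $\partial_jF_{12}=\partial_1F_{j2}-\partial_2F_{j1}$, formula \eqref{moments} shows that
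\[
v_j=\lim\eps\lambda^{-1}\nabla_j\sigma^\eps(y_\eps).
\]
Choosing $y_\eps$ below a maximum point of $|Y|$ proves the first part of \eqref{claim}.

We next apply Lemma \ref{coord}. By \eqref{quadratic} and \eqref{metric}, $\B=O(\lambda^2)$. So on the disc $x=0$ the fields $\lambda^{-2}\nabla_jZ_j$ subconverge to a decaying limit $\Xi$, and \eqref{proj} gives
\begin{equation}\label{PiXi}
\Pi_0\Xi=-\tfrac12\theta^2\grad V_P(\sigma_0).
\end{equation}
After division by $\lambda^2$, the right-hand sides of \eqref{xieta} and the errors \eqref{err} have limits independent of $x$. For \eqref{err} this follows from \eqref{commute} and $\mathsf a_\alpha(y,0)=0$. Bounded solutions of the limiting equations are unique, so the limits of $\xi/\lambda^2$ and $\eta/\lambda^2$ are independent of $x$ too.

Let $\B_0$ be the Bogomolny expression computed with the Euclidean metric in $t$. The fields $\partial_\alpha$ and $e_\alpha$ differ by $\eps^2$ times a quadratic polynomial in $t$, up to higher order. Hence $\B_0/\lambda^2$ also has an $x$-independent limit, and $\nabla_j\nabla_j\B_0=o(\lambda^2)$. On the other hand, \eqref{commute} gives for any pair
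\[
\nabla_j\nabla_j\B_0=\D(\nabla_jZ_j)+\sum_j\mathcal Q(Z_j),\qquad\mathcal Q(\phi,a)=\big(-2i(a_1+ia_2)\phi,\ |\phi|^2\big),
\]
with the Euclidean operator $\D$. Therefore $\D\Xi=-\sum\mathcal Q(\sV_{v_j})$. The same identity for the family \eqref{universal} gives $\D(\nabla_{v_j}\sV_{v_j})=-\sum\mathcal Q(\sV_{v_j})$. By (V3),
\[
\Xi=\nabla_{v_j}\sV_{v_j}+\sV_b+\Theta\chi
\]
for some $b$ and $\chi$. Apply the functional $(\phi,a)\mapsto\frac1{2\pi}\int t^k\,da$. By \eqref{moments} it vanishes on $\nabla_v\sV_v$, and it clearly vanishes on $\Theta\chi$. So $b=\lim\eps^2\lambda^{-2}\Delta^\perp\sigma^\eps(y_\eps)$. Now \eqref{proj} and \eqref{PiXi} give
\[
b+\Gamma(v_j,v_j)+\tfrac12\theta^2\grad V_P(\sigma_0)=0,
\]
which is the second part of \eqref{claim}.

By \eqref{claim} and Lemma \ref{gradient}, $\sigma^\eps$ is bounded in $C^{1,\gamma}$ and $\J_Q(\sigma^\eps)\to0$ uniformly. A subsequence converges in $C^1$ to a balanced section $\sigma$, which is smooth by elliptic regularity. Every blow-up limit at points $y_\eps\to y$ is then $U_{\sigma(y)}$. \qed

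\section{Proof of Theorem \ref{T4}}\label{S7}

Let $g_0$ be a rotationally symmetric metric on $S^2$ containing a flat disc $\{|z|<1\}$ centred at a pole. Let $\varphi$ be a smooth function, invariant under the half-turn $z\mapsto-z$ and equal to $\RE z^2$ on the disc. With $\mathbb T^m=\R^m/\mathbb Z^m$ and $0<\delta<1$, set
\[
\tilde N=\mathbb T^m\times S^2,\qquad g=\rho^2dy^2+g_0,\qquad\rho=e^{-\delta\varphi/(2m)},\qquad\tilde M=\mathbb T^m\times\{0\}.
\]
Then $\tilde M$ is totally geodesic, its normal connection is trivial, and $\ip{Pz,z}=\delta\RE z^2$. Hence
\[
V_P=\delta\RE\sigma_2\qquad\text{for }Q\geq2.
\]
Let $(N,M)$ be the quotient by the free isometric involution $(y,z)\mapsto(y+(\frac12,0,\dots,0),-z)$. Normal fields of $M$ lift to functions with zero mean on $\mathbb T^m$. Since $\delta<4\pi^2$, $M$ is strictly stable. Balanced sections and solutions of \eqref{GL} lift to the cover, so it suffices to prove non-existence for $\tilde M$ when $\delta$ is small.

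\subsection{Bounded balanced sections}\label{S71}
\emph{Given $Q\geq2$ and $K$, for small $\delta$ there is no balanced section with $\mu(\sigma)\leq K$.}

Suppose that there is such a sequence with $\delta\to0$. By Lemma \ref{gradient} it subconverges in $C^1$ to a harmonic map $\mathbb T^m\to\M$. This map is a constant $\sigma_0$, because $\mu$ is strictly convex. From
\[
\|\nabla\sigma\|_\infty\leq C\|\Delta\sigma\|_\infty\leq C\|\nabla\sigma\|_\infty^2+C\delta
\]
we get $\|\nabla\sigma\|_\infty\leq C\delta$. Integrating \eqref{JQ} over $\mathbb T^m$ and dividing by $\delta$ gives $\grad\RE\sigma_2=0$ at $\sigma_0$. This is absurd, since $\RE\sigma_2$ is a coordinate function.

\subsection{Proof of (a)}
Let $Q=2$. The space $\M$ is the Riemannian product of the flat plane of centres of mass and the surface $\M^0=\{\sigma_1=0\}$, see \cite{Samols} or \cite[Lemma 2.5]{LO}. The potential splits accordingly. So for a balanced section, $\sigma_1$ is a Jacobi field of $\tilde M$, and it vanishes since $0<\delta<4\pi^2$. On $\M^0$ we have
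\begin{equation}\label{M0}
\mu\asymp1+|\sigma_2|,\qquad|d\sigma_2|_G^2\asymp\mu,\qquad|\Hess\sigma_2|_G\leq C.
\end{equation}
On compact sets this is clear. Near infinity it follows from Lemma \ref{moment}. Indeed, $\sE$ spans $T\M^0$ over $\C$, and we have $\sE\sigma_2=2\sigma_2$, $|\sE|_G^2=|\sigma_2|+O(1)$ and $|\nabla_\sE\sE|_G\leq C|\sE|_G$. Moreover the Hessian of a holomorphic function is complex bilinear.

We use Almgren's frequency function with a Gaussian weight. Lift $\sigma$ to $\R^m$, take any point as the origin, and let $\Psi_r(x)=r^{-m}e^{-|x|^2/2r^2}$, so that $r\partial_r\Psi_r=r^2\Delta\Psi_r$. Define
\[
D=r^2\int\Psi_r|\nabla\sigma|_G^2,\qquad I=\int\Psi_r\,\mu(\sigma),\qquad\sn=\frac DI,\qquad\varkappa^2=\frac1I\int\Psi_r|x\cdot\nabla\sigma|_G^2.
\]
By \eqref{virial} and Lemma \ref{moment},
\begin{equation}\label{subh}
\Delta\mu(\sigma)\geq2|\nabla\sigma|_G^2-2\delta\mu(\sigma).
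\end{equation}
We have $rI'=r^2\int\Psi_r\Delta\mu(\sigma)=\int\Psi_r\,x\cdot\nabla\mu(\sigma)$ and $|\grad\mu|_G^2\leq4\mu$. Hence
\[
2\sn-2\delta r^2\leq rI'/I\leq2\varkappa.
\]
By \eqref{M0}, $|\T(\sigma)|_G\leq C\delta\sqrt\mu$. Pohozaev's identity for the vector field $\Psi_rx$ then gives
\[
rD'=2\varkappa^2I-2r^2\int\Psi_r\,G(\T(\sigma),x\cdot\nabla\sigma)\geq(2\varkappa^2-C\delta r^2\varkappa)I.
\]
Thus $r\sn'\geq2\varkappa(\varkappa-\sn-C\delta r^2)$ and $\varkappa\geq\sn-\delta r^2$. The bracket is at least $-C\delta r^2$, and when it is negative we have $\varkappa\leq\sn+C\delta r^2$. For $r\leq1$ we conclude that
\[
r\sn'\geq-C\delta r^2(1+\sn).
\]
The periodization of $\Psi_1$ is bounded above and below, so integrating \eqref{subh} over $\mathbb T^m$ gives $\sn(1)\leq C\delta$. Therefore $\sn(r)\leq C\delta$ for all $r\leq1$ and all choices of origin.

Place the origin at a point where $\Lambda=\max|\nabla\sigma|_G/\sqrt{\mu(\sigma)}$ is attained. Let $\mu_0=\mu(\sigma(0))$ and $r=\min(1,1/\Lambda)$. Since $|\nabla\log\mu(\sigma)|\leq2\Lambda$, we have $\mu(\sigma)\asymp\mu_0$ on $B_r$ and $I(r)\leq C\mu_0$. By \eqref{M0} and the frequency bound,
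\[
r^{2-m}\int_{B_r}|\nabla\sigma_2|^2\leq C\delta\mu_0^2,\qquad|\Delta\sigma_2|\leq C(\Lambda^2+\delta)\mu_0\quad\text{on }B_r.
\]
Also $|\nabla\sigma_2(0)|\asymp\Lambda\mu_0$. The interior gradient estimate on $B_{\theta r}$ gives
\[
\Lambda\leq C_\theta\sqrt\delta/r+C\theta r(\Lambda^2+\delta).
\]
Fixing $\theta$ small, we get $\Lambda\leq C\sqrt\delta\max(1,\Lambda)$, so $\Lambda\leq C\sqrt\delta$ for small $\delta$. Then $\mu(\sigma)\asymp\mu_0$ and $|\Delta\sigma_2|\leq C\delta\mu_0$ on all of $\mathbb T^m$, which improves the bound to $\Lambda\leq C\delta$. Finally,
\[
\Delta\RE\sigma_2=\Hess(\RE\sigma_2)(\nabla_j\sigma,\nabla_j\sigma)-\tfrac\delta2|d\RE\sigma_2|_G^2\leq(C\delta^2-c\delta)\mu_0<0
\]
everywhere on $\mathbb T^m$ if $\delta$ is small. This is impossible. \qed

\subsection{Proof of (b)}
Let $m=1$. Suppose that for arbitrarily small $\delta$ there is a sequence of solutions satisfying \eqref{conc}. We lift them to $\tilde N$, where they have degree $Q$ on each sphere $\{y\}\times S^2$. We use the monotonicity formula and the pointwise bounds of \cite[Sections 4 and 5]{PS}, in the following rescaled form. For solutions of bounded energy, small $\eps$ and $1\leq r\leq c/\eps$,
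\begin{equation}\label{density}
\int_{B_r}e\leq Cr\quad\text{for all balls},\qquad\int_{B_r}e\geq cr\quad\text{for balls centred on }\Z.
\end{equation}
The constants are uniform in $\delta$, because our metrics lie in a compact family.

The upper bound implies the hypothesis of (MP), so \eqref{decay} holds. The lower bound shows that $\Z$ converges to $\tilde M$ in the original metric, and that it is covered by $C/\eps$ unit balls. Writing $\av f=\eps\int_{\tilde N}f$, we thus have $\av{e^{-c\sd}}\leq C_c$ for every $c>0$.

Let $H=\max_\Z|t|$. By Theorem \ref{T3} and \S\ref{S71}, $\liminf_{\eps\to0}H$ tends to infinity as $\delta\to0$. So we can choose a diagonal sequence with
\[
\delta\to0,\qquad\eps\leq\delta,\qquad H\to\infty,\qquad\eps H\to0,\qquad\av e\to2\pi Q.
\]
Put $\vartheta=\delta\eps^2H^2$. We use $x=y/\eps$ and the frame $e_3=\rho^{-1}\partial_x$, $e_\alpha=\partial_\alpha$. Over the flat disc, $\rho-1$, the connection coefficients, their derivatives and the curvature are $O(\delta\eps^2(1+|t|)^2)$, and $|t|\leq H+\sd$. Outside the disc, where any oriented frame of $S^2$ may be used, $\sd\geq c/\eps$. Hence the flat versions of \eqref{bochner} and \eqref{xieta} hold up to errors $O(\vartheta e^{-c\sd})$. Also $|F|\leq w+C\vartheta$, by \eqref{discrepancy}.

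\medskip\noindent\emph{Step 1: we show that}
\begin{equation}\label{L1}
\av{\sk+|\xi|+|\eta|}\leq C\vartheta.
\end{equation}
For a vector field $X(t)$ tangent to the flat disc and compactly supported in it, $\operatorname{div}T=0$ gives
\begin{equation}\label{stationary}
\av{T_{\alpha\beta}\partial_\alpha X^\beta+T_{33}\,X\log\rho}=0.
\end{equation}
Take $X=t$, cut off near $|z|=1$. By \eqref{stress} we get $\av\sk\leq C\vartheta$.

Testing with the fields $f(x)\partial_x$ shows that $\int_{\{x\}\times S^2}\rho T_{33}$ is constant. Here $T_{33}=\sJ_{12}+\xi^2+|\eta|^2-\sk$ and $\int_{S^2}\sJ=2\pi Q$. So the function
\[
B(x)=\int_{\{x\}\times S^2}\xi^2+|\eta|^2
\]
differs from its mean $B_0$ by a function whose mean absolute value is $O(\vartheta)$. Moreover $B_0\to0$, because $\av e\to2\pi Q$. Kato's inequality in \eqref{xieta} and the $L^1$ bound in (MP) give
\[
\av{|\xi|+|\eta|}\leq C(B_0+\vartheta).
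\]
Suppose that $B_0/\vartheta\to\infty$ along a subsequence. Then $B_0/2\leq B\leq2B_0$ on at least half of the fibres. On these fibres $\sup(|\xi|+|\eta|)=o(1)$, since $|\xi|$ and $|\eta|$ are uniformly Lipschitz. Hence $B_0/4\leq o(1)\av{|\xi|+|\eta|}=o(B_0)$, a contradiction. This proves \eqref{L1}.

\medskip\noindent\emph{Step 2: at scale $H$ the set $\Z$ approaches finitely many lines.}
Let $\chi\in C_c^\infty(\C)$. The form $\sJ$ is closed and $|\sJ_{3\alpha}|\leq C\sqrt{e\sk}$. So the oscillation in $x$ of $\int_{\{x\}\times S^2}\chi(t/H)\sJ$ is at most
\[
C(\eps H)^{-1}\av{\sqrt{e\sk}}\leq C\sqrt\delta\to0.
\]
Furthermore $H^{-1}\int_{\tilde N}|e-\sJ_{12}|\leq C\delta\eps H\to0$ by \eqref{L1}. Now dilate the measures $H^{-1}e\,d\mathrm{vol}$ by $1/H$ about points of $\tilde M$. Along a subsequence they converge to $dx\otimes\mm$, where $\mm$ is a finite measure on $\C$ which does not depend on the choice of the points.

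Let $\Sigma$ be the set of limit points of $t/H$ along points of $\Z$. By \eqref{decay}, $\mm$ is supported on $\Sigma$. By \eqref{density}, each point of $\Sigma$ is an atom of mass at least $c$. So $\Sigma$ is finite. By the definition of $H$, it contains a point $t_0$ with $|t_0|=1$.

\medskip\noindent\emph{Step 3: the line at $t_0$ is not in equilibrium.}
Choose $\chi$ equal to $1$ near $t_0$ and to $0$ near the other points of $\Sigma$. We use $X=\chi(t/H)\bar t_0$ in \eqref{stationary}. Since $X\log\rho=-\delta\eps^2\chi\ip{t_0,t}$, Step 2 gives
\[
\av{T_{33}\,X\log\rho}=-\frac\vartheta H\big(\mm(\{t_0\})+o(1)\big).
\]
Let $0\leq\chi_1\in C_c^\infty(\C\setminus\Sigma)$ be equal to $1$ on the support of $\nabla\chi$. On the support of $\chi_1(t/H)$ we have $\sd\geq cH$. There $e=o(1)$, and the equations \eqref{bochner} for $\nabla_3u$ and $F_{3\alpha}$ give $\Delta\sk\geq\sk-C\vartheta e^{-c\sd}$. Integrating against $\chi_1(t/H)$, we find
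\[
\av{\chi_1\sk}\leq CH^{-2}\av\sk+o(\vartheta)=o(\vartheta).
\]
By \eqref{stress} and \eqref{L1}, it follows that $\av{T_{\alpha\beta}\partial_\alpha X^\beta}=o(\vartheta/H)$. Since $\mm(\{t_0\})>0$, this contradicts \eqref{stationary}. \qed

\section{Proofs of Lemmas \ref{moment} and \ref{Liouville}}\label{S8}

\subsection{Proof of Lemma \ref{moment}}
The arguments for (i) and for the gradient formula are as in \cite{LO}.

(i) Let $h_1$ be the function $h$ of the degree-one vortex centred at $0$, and put $\tilde h=\sum_\ell h_1((t-z_\ell)/\sqrt Q)$. The mean of $Q$ numbers in $[0,1]$ is at least their product, so
\[
\Delta\tilde h\geq e^{\tilde h}-1+4\pi\sum_\ell\delta_{z_\ell}.
\]
By comparison $\tilde h\leq h<0$, which gives the bounds on $h$ and $w$. Testing $\Delta h=4\pi\sum\delta_{z_\ell}-2w$ with $|t|^2$ gives $\mu=\sum|z_\ell|^2-\frac1\pi\int h$. The formula for $V_P$ follows from \eqref{moments}.

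(ii) Rotating the zeros rotates the vortex, so $\sV_{i\sE}=-(\nabla_{it}\su,\iota_{it}\sF)+\Theta\chi$ for a decaying $\chi$. Multiplication of $\phi$ and $a_1+ia_2$ by $i$ is an isometry. It sends $\sV_v$ to $\sV_{iv}$, and $(\nabla_X\su,\iota_X\sF)$ to $(\nabla_{iX}\su,\iota_{iX}\sF)$ for planar vector fields $X$. Hence, for the radial field $X=t$,
\[
\sE=-\Pi_0(\nabla_X\su,\iota_X\sF)=\tfrac12\grad\mu
\]
by \eqref{proj}. Since a projection does not increase norms, $\pi|\sE|_G^2\leq\frac12\int|t|^2e=\pi\mu-4\pi Q$. The lower bound follows from (iii), proved next. Indeed,
\[
\sE(|\sE|_G^2)=\Hess\mu(\sE,\sE)\geq2|\sE|_G^2=\sE\mu,
\]
and every orbit of $\sE$ emanates from $0$. So $|\sE|_G^2\geq\mu-\mu(0)$.

(iii) Let $s$ be the complex parameter on the line $\sigma+sv$. From \eqref{universal},
\[
\phi=(p_s-p\psi_s)e^{-\psi/2},\qquad|a|^2=4|\psi_{s\bar t}|^2,\qquad w=2\psi_{t\bar t}.
\]
For a constant complex direction $\partial_\varsigma=\partial_s+c\,\partial_t$, differentiating \eqref{psi} twice gives
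\begin{equation}\label{psh}
(-\Delta_t+|\su|^2)\psi_{\varsigma\bar\varsigma}=|p_\varsigma-p\psi_\varsigma|^2e^{-\psi}\geq0.
\end{equation}
The function $\psi_{\varsigma\bar\varsigma}$ decays at infinity by (V2), so it is nonnegative. Thus $\psi$ is plurisubharmonic, and $|a|^2\leq2w\,\psi_{s\bar s}$. Since $G$ is K\"ahler and $\grad\mu$ is holomorphic, $\Hess\mu$ is Hermitian. Therefore
\[
\Hess\mu(v,v)=2\mu_{s\bar s}=\frac1{2\pi}\int|t|^2\Delta_t\psi_{s\bar s}=\frac2\pi\int\psi_{s\bar s}\geq\frac1\pi\int\frac{|a|^2}w.
\]
Integrating \eqref{psh} with $c=0$ gives $\int|\su|^2\psi_{s\bar s}=\int|\phi|^2$. Since $|\su|^2+2w=1$, we obtain $\int\psi_{s\bar s}\geq\int|\phi|^2+|a|^2=\pi G(v,v)$. Finally, by (i), (MP) holds uniformly in $\sigma$. So \eqref{psh} also gives $\int\psi_{s\bar s}\leq C\int|\phi|^2$. \qed

\subsection{Proof of Lemma \ref{Liouville}}
A bar denotes integration in $t$. By \eqref{discrepancy} and (MP), $|F|\leq w$. In the same way, \eqref{bochner} and \eqref{xieta} give $(-\Delta+|u|^2)(|F'|-\xi)\leq0$, so $|F'|\leq\xi$. Hence \eqref{stress} yields
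\[
\sum_j(e-T_{jj})\leq2\sx,\qquad T_{11}+T_{22}\geq2\sk.
\]
The tensor $\bar T_{jk}-2\pi Q\delta_{jk}$ is divergence-free on $\R^m$. It is bounded above by $\bar\sx\,\delta_{jk}$, and its trace is at least $(m-2)\bar\sx$. Testing with the field $x$ on $B_r$ gives $(m-2)\int_{B_r}\bar\sx\leq r\int_{\partial B_r}\bar\sx$. That is,
\begin{equation}\label{monotone}
r^{2-m}\int_{B_r}\bar\sx\quad\text{is nondecreasing.}
\end{equation}

Next, $\operatorname{div}T=0$ implies $\partial_j\partial_k\int|t|^2T_{jk}\,dt=2(\bar T_{11}+\bar T_{22})\geq4\bar\sk$. We test this with the Gaussian $\Psi_r$ of Section \ref{S7}. Since $\int|t|^2|T|\,dt$ is bounded, $D(r)=r^2\int\Psi_r\bar\sk$ is bounded. We also have $|T_{jk}-e\delta_{jk}|\leq C\sk$ and $\int|t|^2\sk\,dt\leq C\bar\sk^{1/2}$. The same test therefore gives
\[
4D(r)\leq r\partial_r\int\Psi_r|t|^2e+C\int\Psi_{2r}\bar\sk^{1/2}\leq r\partial_r\int\Psi_r|t|^2e+\frac Cr.
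\]
Thus $\int_1^\infty D(r)\,dr/r<\infty$. Since $D(r)\leq CD(r')$ for $r\leq r'\leq2r$, it follows that $D(r)\to0$. With $\chi_r=e^{-|x|/r}$ we deduce
\begin{equation}\label{ksmall}
r^{2-m}\int\chi_r\sk\to0\quad\text{as }r\to\infty.
\end{equation}

It remains to replace $\sk$ by $\sx$. Multiply the equations \eqref{xieta} by $\chi_r\xi$ and $\chi_r\eta$ and integrate. For large $r$, coercivity gives
\[
\int\chi_r(\xi^2+|\eta|^2)\leq C_1\int\chi_r\big(\sk+|\xi||\eta|^2\big).
\]
There is $c_1>0$ such that $|\xi|\leq1/(2C_1)$ on the fibre over $x$ whenever $\int_{B_1(x)}\bar\sk\leq c_1$. Otherwise, a limit of translates of $U$ would have $\sk=0$ over $B_1$ and $\xi\not\equiv0$ on the central fibre. That fibre would be a planar solution of finite energy and flux $2\pi Q$, contradicting (V1).

On the fibres where this smallness condition holds, the last term is absorbed on the left. On the other fibres, $\int|\xi||\eta|^2dt\leq C\leq Cc_1^{-1}\int_{B_1(x)}\bar\sk$. Hence $\int\chi_r\sx\leq C\int\chi_r\sk$. By \eqref{monotone} and \eqref{ksmall}, $\sx\equiv0$. So $U$ is independent of $x$ up to gauge, and it is a vortex by (V1). \qed

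\end{document}
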